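\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\class}{\operatorname{class}}
\newcommand{\level}{\operatorname{level}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\pen}{\operatorname{pen}}
\newcommand{\gain}{\operatorname{gain}}
\newcommand{\Lcal}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}

\begin{document}

\title{\Large Optimal Online Buy-at-Bulk for All Concave Costs at Once}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Umboh (\emph{SODA} 2015) gave a deterministic $O(\log k)$-competitive
algorithm for online multicommodity rent-or-buy with $k$ terminals. We
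obtain the same ratio for every concave cost function, in a metric that is
revealed along with the terminals.
\begin{enumerate}
\item Oblivious buy-at-bulk. For distinct pairs with unit demands, one
  deterministic online routing is $O(\log k)$-competitive for all concave
  cost functions simultaneously. For general integer demands of total $D$,
  the ratio is $O(\log D)$. This answers a question of Gupta, Ravi, Talwar
  and Umboh (\emph{SODA} 2017), who achieved $O(\log^{2.5}k)$
  deterministically and $O(\log^2 k)$ with randomization, for a single sink.
\item Buy-at-bulk with a known cost function. Here we get a deterministic
  ratio of $O(\log k)$ however large the demands are. The best previous
  multicommodity ratio was $O(\log^2 k)$ and required randomization.
\end{enumerate}
Both ratios match the lower bound for online Steiner tree. The oblivious
result rests on a geometric fact: in any metric, the places where a network
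of length $b$ is far from one-dimensional have total size $O(b)$, summed over
all distance scales.
\end{abstract}

\section{Introduction}
\label{sec:intro}

In buy-at-bulk network design, demands must be routed through a metric space
whose edges offer economies of scale. Sending $x$ units over an edge costs
its length times $f(x)$, where $f$ is concave. Online, the demands arrive one
at a time and each must be given a permanent path on arrival. The choice
$f(x)=\min\{x,1\}$ gives online Steiner forest, and $f(x)=\min\{x,M\}$ gives
online rent-or-buy. Throughout, $k$ is the number of distinct points that
appear in requests.

We show that the optimal competitive ratio of this problem is
$\Theta(\log k)$, and that for unit demands it is attained by a deterministic
algorithm that never looks at $f$.

Two approaches were available before. The first routes on a random tree that
approximates the metric~\cite{AA97}. It handles every concave function, but
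when the metric is revealed online it is only known to give
$O(\log^2 k)$~\cite{GRTU17,BFU20,CH26}. The second, developed by
Umboh~\cite{Umboh15}, uses deterministic rules that compare the demand in a
small ball with a threshold. It gives the optimal ratio for
rent-or-buy~\cite{Umboh15}, and for a known concave function when all demands
share one sink~\cite{GRTU17}. We extend the second approach to arbitrary
pairs and to all thresholds at once.

\subsection{Our Results}

We work in the model of~\cite{Umboh15}. There is a complete graph whose edge
lengths form a finite metric $(V,d)$, and distinct points are at distance at
least $1$. Request $i$ consists of distinct points $s_i,t_i$ and a positive
integer demand $w_i$. The algorithm sees only the distances among the points
requested so far, and it must commit to an $(s_i,t_i)$-path $P_i$. It knows
neither $k$ nor the total demand $D=\sum_i w_i$.

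A \emph{cost function} is a concave nondecreasing
$f:[0,\infty)\to[0,\infty)$ with $f(0)=0$. The \emph{load} of an edge $e$ in
a routing $P$ is $x_e=\sum_{i:e\in P_i}w_i$, and
$\cost_f(P)=\sum_e d(e)f(x_e)$. The offline optimum $\OPT_f$ may use all of
$V$.

\paragraph{Oblivious buy-at-bulk.}
In the \emph{oblivious} problem, $f$ is not given to the algorithm. For a
single sink and unit demands, Gupta, Ravi, Talwar and Umboh~\cite{GRTU17}
gave a deterministic $O(\log^{2.5}k)$-competitive algorithm and a randomized
$O(\log^2k)$-competitive one. They asked whether $O(\log k)$ is possible. Our
main theorem shows that it is, deterministically and without a common sink.

\begin{theorem}
\label{thm:obl}
There is a deterministic online algorithm whose routing $P$ satisfies
\[\cost_f(P)\le O(\log (2D))\,\OPT_f\]
for every cost function $f$ simultaneously.
\end{theorem}

With unit demands, $D$ is the number of requests, which is the parameter used
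in~\cite{GRTU17}. If the requested pairs are also distinct, then $D\le k^2$
and the ratio is $O(\log k)$. A single routing then has the rent-or-buy
guarantee of~\cite[Theorem 1.2]{Umboh15} for every value of
$M$.\footnote{In~\cite{Umboh15} the algorithm must also decide online which
edges to buy. Buying an edge as soon as its load reaches $M$ costs at most
twice $d(e)\min\{x_e,M\}$.}

\paragraph{Buy-at-bulk with a known cost function.}
When $f$ is given, the dependence on the demands disappears. The next theorem
extends both the rent-or-buy theorem of~\cite{Umboh15} and the single-sink
theorem of~\cite{GRTU17}. It improves on the randomized $O(\log^2 k)$ ratio
obtained from online embeddings~\cite{BFU20,CH26}.

\begin{theorem}
\label{thm:known}
There is a deterministic online algorithm that, given a cost function $f$, is
$O(\log k)$-competitive for arbitrary pairs and arbitrary positive integer
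demands.
\end{theorem}

The hidden constants are absolute, and we have not tried to optimize them or
the running time. Both theorems are tight by the lower bound of Imase and
Waxman for online Steiner tree~\cite{IW91}. We do not know whether an
oblivious algorithm can achieve $O(\log k)$ when $D$ is superpolynomial in
$k$.

\paragraph{Our Techniques.}
It is enough to be competitive for the functions $\min\{x,2^m\}$~\cite{GE05}.
As in~\cite{GRTU17}, we keep a spanner-like network for each \emph{level}
$l$, which serves places where about $2^l$ units of demand have gathered.
Suppose that an optimal solution for $\min\{x,2^m\}$ buys edges of total
length $b$. Ignoring its rental cost, each of our networks of level $l\ge m$
has length $O(b\log k)$. There are $O(\log D)$ levels, so adding these bounds
loses a logarithmic factor. We need the \emph{union} of the networks to have
length $O(b\log D)$. Three ideas achieve this.

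First, demand changes level at \emph{hubs}, and every lower level may have to
connect to a given hub. An averaging argument finds hubs that are cheap for
all lower levels together. Second, call a place \emph{crowded} at scale $2^j$
if the bought edges pass near many well-separated points within distance
$O(2^j)$ of it. We prove that crowded places have total size $O(b)$ over all
scales, so each level can afford its own edges there. Third, away from
crowded places we make the levels share edges, by moving their vertices to a
constant number of common points. The algorithm knows neither $m$ nor the
bought edges, and one rule for moving vertices works for all of them.

\subsection{Related Work}

Imase and Waxman~\cite{IW91} determined the competitive ratio of online
Steiner tree, and Berman and Coulston~\cite{BC97} did so for Steiner forest.
For rent-or-buy, Awerbuch, Azar and Bartal~\cite{AAB04} obtained a randomized
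$O(\log k)$ ratio, which Umboh~\cite{Umboh15} matched deterministically.

If the whole $n$-point metric is known in advance, buy-at-bulk has a
randomized $O(\log n)$-competitive algorithm~\cite{AA97,FRT04} and a
deterministic $O(\log^2 n)$-competitive one~\cite{GHR06}. Bartal, Fandina and
Umboh~\cite{BFU20} showed that online tree embeddings cannot have distortion
$O(\log k)$. They, and later Coester and Huang~\cite{CH26}, nevertheless used
online embeddings to get randomized polylogarithmic ratios. Their results
apply to subadditive network design, which is more general than our problem.
Offline, simultaneous approximation for a single sink was introduced by Goel
and Estrin~\cite{GE05} and improved to a constant factor by Goel and
Post~\cite{GP12}.

We borrow several tools. Distance classes and charging to disjoint witness
sets come from~\cite{Umboh15}. Choosing a level by local density and keeping
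an online spanner per level come from~\cite{GRTU17}. The spanner rule and its
girth analysis are due to Alth\"ofer et al.~\cite{ADDJS93}. The thinning of
levels in Section~\ref{sec:known} is a form of the cable pruning of Guha,
Meyerson and Munagala~\cite{GMM09}.

Our bound on crowded places is inspired by Jones's traveling salesman
theorem~\cite{Jones90}, by which a curve of finite length is nearly straight
at most places and scales. Schul~\cite{Schul07} proved a version for Hilbert
space, and David and Schul~\cite{DS21} one for doubling metrics, both using
martingales that distribute length across scales. Our statement is coarser,
but it needs no doubling assumption and allows gaps in the curves. We prove
it directly.

\paragraph{Roadmap.}
Section~\ref{sec:prelim} sets up the quantities that we charge to.
Section~\ref{sec:warm} builds the routing scheme used in both theorems and
proves Theorem~\ref{thm:known}. Section~\ref{sec:crowded} bounds the crowded
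places, and Section~\ref{sec:obl} proves Theorem~\ref{thm:obl}.

\section{Basics of the Charging Scheme}
\label{sec:prelim}

Logarithms are to base $2$ and balls $B(z,r)$ are closed. A set is
\emph{$r$-separated} if its members are pairwise more than $r$ apart. The
total length of an edge set $H$ is $c(H)$. We write $\cost_M$ for the cost
under $\min\{x,M\}$.

A \emph{terminal} is an endpoint of a particular request, so several
terminals may lie at one point. Let $k_i$ be the number of distinct points in
the first $i$ requests, let $\lambda_i=\lceil\log k_i\rceil$, and let
$\lambda=\lceil\log k\rceil$. A terminal $x$ of request $i$ has \emph{weight}
$\omega(x)=\lambda_iw_i$ and $\class(x)=\lfloor\log d(s_i,t_i)\rfloor$. The
factor $\lambda_i$ will pay for the stretch of our spanners. A \emph{scale}
is an integer $j\ge-6$, and all sums over $j$ range over scales.

In the analysis, we fix a routing $P^*$ of the requests along simple paths
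and an arbitrary edge set $F$. We think of $F$ as bought and of the other
edges as rented. Define
\[b=c(F),\qquad \rho_i=c(P_i^*\setminus F),\qquad R=\sum_iw_i\rho_i,\qquad
\beta_l=\lambda\,(b+2^{-l}R).\]
Note that $\beta_l$ is nonincreasing in $l$. Our lemmas hold for every choice
of $P^*$ and $F$. If $F$ is the set of edges with load at least $2^l$ in
$P^*$, then
\begin{equation}
\label{eq:ref}
2^lb+R=\cost_{2^l}(P^*)\qquad\text{and}\qquad
2^l\beta_l=\lambda\cost_{2^l}(P^*).
\end{equation}

To speak of parts of edges, we replace each edge $e$ by an interval of length
$d(e)$ and call the resulting space $\Gamma$. Its shortest-path metric
extends $d$, and we denote it by $d$ as well.

\begin{definition}
A terminal $x$ of request $i$ is \emph{$j$-anchored} if $\class(x)\ge j$ and
$\rho_i\le2^{j-3}$. A point of $V$ is \emph{$j$-near} if it lies within $2^j$
of a $j$-anchored terminal, and \emph{$j$-far} otherwise.
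\end{definition}

We charge anchored terminals to $b$ and the others to $R$.

\begin{lemma}
\label{lem:anchored}
For each $j$, let $A_j$ be a $2^{j-1}$-separated set of $j$-anchored
terminals. Then $\sum_j2^j|A_j|=O(\lambda b)$.
\end{lemma}

\begin{proof}
The balls $B(x,2^{j-2})\subseteq\Gamma$ for $x\in A_j$ are disjoint. The path
of $P^*$ that starts at $x$ has length at least $2^{j-2}$ inside the ball of
$x$, and at most $2^{j-3}$ of this lies outside $F$. Hence
$2^{j-3}|A_j|\le b$. Also $|A_j|\le k$. The scales with $2^j\le b/k$
therefore contribute at most $2b$, and those with $2^j>8b$ contribute
nothing. Each of the $O(\lambda)$ other scales contributes at most $8b$.
\end{proof}

\begin{lemma}
\label{lem:unanchored}
Let $U_j$ be the set of terminals of class at least $j$ that are not
$j$-anchored. Then $\sum_j2^j\omega(U_j)\le32\lambda R$.
\end{lemma}

\begin{proof}
A terminal of request $i$ is in $U_j$ only if $2^j<8\rho_i$, so it
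contributes at most $16\rho_i\lambda w_i$ in total.
\end{proof}

\begin{corollary}
\label{cor:pack}
For each $j$, let $Y_j\subseteq V$ be $2^{j+2}$-separated.
\begin{enumerate}
\item[(a)] If each $y\in Y_j$ is $j$-near, then
  $\sum_j2^j|Y_j|=O(\lambda b)$.
\item[(b)] If each $y\in Y_j$ is $j$-far, and the terminals of class at least
  $j$ in $B(y,2^j)$ weigh at least $M$, then
  $\sum_j2^j|Y_j|\le32\lambda R/M$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), replace each $y$ by a $j$-anchored terminal within $2^j$ of it and
use Lemma~\ref{lem:anchored}. For (b), the balls $B(y,2^j)$ are disjoint and
contain no $j$-anchored terminal, so $M|Y_j|\le\omega(U_j)$. Now use
Lemma~\ref{lem:unanchored}.
\end{proof}

\section{Warm up: A Known Cost Function}
\label{sec:warm}

We describe a routing scheme with two parameters. One is a set $\Lcal$ of
nonnegative integers, called \emph{levels}, with $0\in\Lcal$. The other is a
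rule $\varphi$ for moving vertices slightly. Theorems~\ref{thm:obl}
and~\ref{thm:known} use different choices of these parameters.

The scheme creates \emph{hubs} and \emph{nodes}. Each has a level, a scale,
and a position at a terminal that has arrived. Distances between them are
distances between their positions. The \emph{size} of a hub or node of scale
$j$ is $2^j$.

\subsection{Choosing Hubs}

Let $x$ be a terminal of request $i$ and let $j\le\class(x)$ be a scale. The
\emph{witness set} $W_j(x)$ consists of the terminals of requests
$1,\dots,i$ that have class at least $j$ and lie in $B(x,2^j)$. The
\emph{density} of $x$ at scale $j$ is $\mu_j(x)=\omega(W_j(x))\ge1$. It is
fixed when $x$ arrives.

\paragraph{Intuition.}
If $x$ has density about $2^l$ at scale $j$, we send it to a nearby hub of
level $l$. Any witness would be close enough to serve as that hub. However,
an outlier would force all lower levels to build edges out to it. So we pick
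a witness that also has reasonably high density at smaller scales.

\paragraph{Algorithm.}
For a terminal $z$ of class at least $j$ and integers $0\le a\le l$, define
the \emph{penalty}
\[\pen^{l,j}_a(z)=\sum\bigl\{2^{j'}:\ j'\text{ is a scale},\
j-a\le j'\le j,\ \mu_{j'}(z)<2^{l-a}\bigr\}.\]
A member $z$ of a witness set $W$ of scale $j$ is \emph{$l$-typical} if
\begin{equation}
\label{eq:typical}
\pen_a^{l,j}(z)\le\frac{2(a+1)^2}{\omega(W)}\sum_{y\in W}\omega(y)
\pen_a^{l,j}(y)\qquad\text{for all }0\le a\le l.
\end{equation}
Such a member exists. By Markov's inequality, the members that violate some
condition carry at most a fraction $\sum_{a\ge0}1/(2(a+1)^2)<1$ of the weight
of $W$. Algorithm~\ref{alg:hub} gives each terminal $x$ a hub $h_j(x)$ at
every scale up to its class.

\begin{algorithm}[ht]
\caption{Hubs for request $i$}
\label{alg:hub}
\begin{algorithmic}[1]
\STATE Compute the witness sets and densities of both terminals of the request
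\FOR{each of the two terminals $x$ and each scale $j\le\class(x)$}
\STATE Let $l$ be the largest level in $\Lcal$ with $2^l\le\mu_j(x)$
\IF{no $(l,j)$-seed lies within $2^{j+2}$ of $x$}
\STATE Declare $x$ an $(l,j)$-seed
\STATE Create the hub of this seed, with level $l$ and scale $j$, at an
$l$-typical member of $W_j(x)$
\ENDIF
\STATE Let $h_j(x)$ be the hub of an $(l,j)$-seed within $2^{j+2}$ of $x$
\ENDFOR
\end{algorithmic}
\end{algorithm}

We have $d(x,h_j(x))\le5\cdot2^j$. In particular, $h_{-6}(x)$ is at the same
point as $x$.

\paragraph{Analysis.}
We begin by bounding the weight that sees low density. For an integer
$l\ge0$, let
\[S_l=\sum_j2^j\,\omega\bigl(\{x:\class(x)\ge j,\ \mu_j(x)<2^l\}\bigr).\]

\begin{lemma}
\label{lem:sparse}
$S_l=O(2^l\beta_l)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:unanchored}, the terms in which $x$ is not $j$-anchored sum
to $O(\lambda R)$. Let $X_j$ be the set of $j$-anchored terminals with
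$\mu_j(x)<2^l$, and let $A_j$ be a maximal $2^{j-1}$-separated subset of
$X_j$. The sets $X_j\cap B(y,2^{j-1})$ for $y\in A_j$ cover $X_j$. Each is
contained in the witness set of its last member to arrive, so it weighs less
than $2^l$. Thus $\omega(X_j)\le2^l|A_j|$, and Lemma~\ref{lem:anchored}
bounds the remaining terms by $O(2^l\lambda b)$.
\end{proof}

For a hub $h$ of level $l$ and scale $j$ created at the terminal $z$, write
$\pen_a(h)=\pen_a^{l,j}(z)$.

\begin{lemma}
\label{lem:hubs}
The hubs of level $l$ have total size $O(\beta_l)$. For $0\le a\le l$, they
satisfy
\[\sum_h\pen_a(h)=O\bigl((a+1)^3\,2^{-a}\beta_{l-a}\bigr).\]
\end{lemma}

\begin{proof}
The $(l,j)$-seeds are $2^{j+2}$-separated, and their witness sets weigh at
least $2^l$. Applying Corollary~\ref{cor:pack} to the near seeds and to the
far seeds gives the first statement.

For fixed $j$ these witness sets are disjoint. Summing~\eqref{eq:typical}
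gives
\[\sum_h\pen_a(h)\le2(a+1)^2\,2^{-l}\sum_j\ \sum_{y:\class(y)\ge j}
\omega(y)\pen_a^{l,j}(y).\]
Each term $2^{j'}\omega(y)$ that arises on the right is a term of $S_{l-a}$,
and it arises only for $j'\le j\le j'+a$. So the double sum is at most
$(a+1)S_{l-a}$, and Lemma~\ref{lem:sparse} completes the proof.
\end{proof}

\subsection{Connecting Hubs}
\label{sec:connect}

\paragraph{Algorithm.}
A request of class $J$ with terminals $s,t$ travels through the hubs
\[h_{-6}(s),\ \dots,\ h_J(s),\ h_J(t),\ \dots,\ h_{-6}(t).\]
Two consecutive hubs form a \emph{leg}. The level of a leg is the smaller of
the two levels, and its scale is the smaller of the two scales. The ends of a
leg of scale $j$ are at most $15\cdot2^j$ apart.

Let $r_j=2^{j+3}$. For each level $l$ and scale $j$, we keep an
$r_j$-separated set $N_{l,j}$ of nodes of that level and scale. We also keep
a graph $G_{l,j}$ on $N_{l,j}\cup N_{l,j+1}$, whose edges we call
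\emph{links}. All of these start empty. When a node $p$ of scale $j$ is
created, it receives a permanent \emph{image} $\varphi(p)$. For now, this may
be any point requested so far that satisfies
\begin{equation}
\label{eq:phi}
d(p,\varphi(p))\le6r_j.
\end{equation}
The image of a link $(p,q)$ is the edge $(\varphi(p),\varphi(q))$, which we
ignore if its ends coincide.

\begin{algorithm}[ht]
\caption{Routing a leg $(u,v)$ of request $i$ with level $l$ and scale $j$}
\label{alg:leg}
\begin{algorithmic}[1]
\FOR{$h\in\{u,v\}$ and each scale $j'\le j$}
\STATE If no node of $N_{l,j'}$ lies within $r_{j'}$ of $h$, create one at
$h$, and call $h$ its \emph{creator}
\STATE Let $n_{j'}(h)$ be a node of $N_{l,j'}$ within $r_{j'}$ of $h$
\ENDFOR
\FOR{consecutive nodes $p,q$ in
$n_{-6}(u),\dots,n_j(u),n_j(v),\dots,n_{-6}(v)$}
\STATE Let $j'$ be the smaller of the scales of $p$ and $q$
\STATE If $G_{l,j'}$ has no $(p,q)$-path with at most $4\lambda_i$ links, add
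the link $(p,q)$
\STATE Follow the image of a $(p,q)$-path in $G_{l,j'}$ with at most
$4\lambda_i$ links
\ENDFOR
\end{algorithmic}
\end{algorithm}

Since $6r_{-6}<1$, the walk produced by Algorithm~\ref{alg:leg} starts at $u$
and ends at $v$. We concatenate the walks of all legs and delete cycles to
obtain $P_i$.

\paragraph{Analysis.}
Every link of $G_{l,j}$ has an end of scale $j$, and its ends are at most
$4r_j$ apart. By~\eqref{eq:phi}, its image has length at most $22r_j$. Summing
over scales, a leg of request $i$ with scale $j$ is routed along a walk of
length $O(\lambda_i2^j)$. Summing over legs gives
\begin{equation}
\label{eq:stretch}
c(P_i)=O(\lambda)\,d(s_i,t_i).
\end{equation}
Let $H_l$ be the set of images of links of level $l$, and let
$H_{\ge m}=\bigcup_{l\ge m}H_l$. We treat $H_{\ge m}$ as our bought edges for
the function $\min\{x,2^m\}$.

\begin{lemma}
\label{lem:rent}
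For each $m\in\Lcal$, we have
$\cost_{2^m}(P)\le2^mc(H_{\ge m})+O(2^m\beta_m)$.
\end{lemma}

\begin{proof}
The edges of $H_{\ge m}$ cost at most $2^mc(H_{\ge m})$. Other edges are used
only by legs of level less than $m$. Such a leg of request $i$ has an end
$h_j(x)$ of level less than $m$. Since $m\in\Lcal$, this means that
$\mu_j(x)<2^m$. The demand $w_i$ times the length of the leg's walk is
$O(w_i\lambda_i2^j)=O(2^j\omega(x))$. Each pair $(x,j)$ belongs to at most
two legs, so these legs cost $O(S_m)$ in total. Now apply
Lemma~\ref{lem:sparse}.
\end{proof}

To bound the bought edges, we first reduce counting links to counting nodes.

\begin{lemma}
\label{lem:girth}
Any $s$ nodes of $G_{l,j}$ span at most $4s$ links.
\end{lemma}

\begin{proof}
As long as $k_i\le\sqrt s$, the whole graph has at most $2\sqrt s$ nodes, so
at most $2s$ links are added in this period. Consider a cycle made of later
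links. When its last link was added, the rest of the cycle had more than
$4\lambda_i>2\log s$ links. A graph on at most $s$ vertices with minimum
degree at least $3$ has a cycle of length less than
$2\log s$~\cite[Corollary 1.3.5]{Diestel}. So every subgraph formed by later
links on our $s$ nodes has a vertex of degree at most $2$. Hence there are at
most $2s$ such links.
\end{proof}

Call a node of scale $j$ \emph{near} or \emph{far} according as its position
is $j$-near or $j$-far. The choice of typical hubs lets us bound the far
nodes of all high levels together.

\begin{lemma}
\label{lem:far}
For every integer $m\ge0$,
\[\sum_{p\text{ far},\ \level(p)\ge m}(\level(p)-m+1)\size(p)=O(\beta_m).\]
\end{lemma}

\begin{proof}
The level and scale of a node are at most those of its creator. Fix $g\ge0$
and a level $l$ with $m\le l\le m+g$. We show that the far nodes of level $l$
created by hubs of level $m+g$ have total size
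$O((g+1)^32^{-g/2}\beta_m)$. This suffices, because there are at most $g+1$
choices of $l$, each has $l-m+1\le g+1$, and $\sum_g(g+1)^52^{-g/2}$
converges.

Let $a=\lfloor g/2\rfloor$ and $l'=m+g-a$, so that $l'\ge m+a$. Consider one
of these nodes, of scale $j'$. Suppose its creator $h$ has scale $j$ and was
created at the terminal $z$. Note that $h$ creates at most one node of level
$l$ at each scale. There are three cases.
\begin{enumerate}
\item $j'<j-a$. The nodes of this kind created by $h$ have total size at most
  $2^{-a}\size(h)$. By Lemma~\ref{lem:hubs}, the sum over $h$ is
  $O(2^{-a}\beta_{m+g})=O(2^{-a}\beta_m)$.
\item $j'\ge j-a$ and $\mu_{j'}(z)<2^{l'}$. The nodes of this kind created by
  $h$ have total size at most $\pen_a(h)$. By Lemma~\ref{lem:hubs}, the sum
  over $h$ is $O((a+1)^32^{-a}\beta_{l'})=O((a+1)^32^{-a}\beta_m)$.
\item $j'\ge j-a$ and $\mu_{j'}(z)\ge2^{l'}$. The node is far and $N_{l,j'}$
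  is $r_{j'}$-separated, so Corollary~\ref{cor:pack}(b) applies with
  $M=2^{l'}$. All nodes of this kind have total size at most
  $32\lambda R/2^{l'}\le32\cdot2^{-a}\beta_m$.
\end{enumerate}
Adding the three cases gives the required bound.
\end{proof}

\begin{corollary}
\label{cor:level}
$c(H_l)=O(\beta_l)$ for every $l\in\Lcal$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:girth},
$c(H_l)\le\sum_j4(|N_{l,j}|+|N_{l,j+1}|)\cdot22r_j$. This is at most a
constant times the total size of the nodes of level $l$. The near nodes
contribute $O(\lambda b)$ by Corollary~\ref{cor:pack}(a). The far nodes
contribute $O(\beta_l)$ by Lemma~\ref{lem:far} with $m=l$.
\end{proof}

\subsection{From Rent-or-Buy to Buy-at-Bulk}
\label{sec:known}

We now prove Theorem~\ref{thm:known}. We may assume $f(1)>0$, since otherwise
$f$ is identically zero.

\paragraph{Algorithm.}
Let $\varphi(p)$ be the position of $p$. Build $\Lcal$ greedily from $0$. The
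level after $l$ is the least integer $l'>l$, if there is one, such that
\begin{equation}
\label{eq:prune}
f(2^{l'})\ge2f(2^l)\qquad\text{and}\qquad
\frac{f(2^{l'})}{2^{l'}}\le\frac12\cdot\frac{f(2^l)}{2^l}.
\end{equation}
Only a finite prefix of $\Lcal$ is needed at any time.

\paragraph{Analysis.}
Let $\alpha=\lim_{x\to\infty}f(x)/x$, and define
$\tilde f(x)=\alpha x+\sum_{l\in\Lcal}f(2^l)\,2^{-l}\min\{x,2^l\}$.

\begin{lemma}
\label{lem:prune}
$f(x)/4\le\tilde f(x)\le5f(x)$ for all $x\ge1$.
\end{lemma}

\begin{proof}
Recall that $f(x)/x$ is nonincreasing, so $\alpha x\le f(x)$.
By~\eqref{eq:prune}, the terms with $2^l\le x$ sum to at most $2f(x)$, and so
do the terms with $2^l>x$. This gives the upper bound.

For the lower bound, let $l$ be the largest level with $2^l\le x$. Suppose
that $l$ has a successor $l'$ in $\Lcal$. Then $l'-1$ violates one of the
conditions in~\eqref{eq:prune}. If it violates the first, then
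$f(x)\le2f(2^{l'-1})<4f(2^l)$, so the term for $l$ is at least $f(x)/4$. If
it violates the second, then
$f(2^{l'})/2^{l'}\ge f(2^l)/2^{l+2}\ge f(x)/(4x)$, so the term for $l'$ is at
least $f(x)/4$.

Now suppose that $l$ is the last level. Both conditions are monotone in $l'$,
so one of them fails for all $l'>l$. Then either $f(x)<2f(2^l)$ or
$\alpha\ge f(2^l)/2^{l+1}\ge f(x)/(2x)$, and the bound follows again.
\end{proof}

Let $P^*$ be optimal for $f$, and write $C_l=2^{-l}\cost_{2^l}(P^*)$. We
apply Corollary~\ref{cor:level} and Lemma~\ref{lem:rent}, choosing $F$ for
each level as in~\eqref{eq:ref}. This gives $c(H_l)=O(\lambda)C_l$, and
therefore
\[2^{-m}\cost_{2^m}(P)\le O(\lambda)\sum_{l\in\Lcal,\ l\ge m}C_l
\qquad\text{for all }m\in\Lcal.\]
Multiply by $f(2^m)$ and sum over $m\in\Lcal$. By~\eqref{eq:prune}, the
values $f(2^m)$ for levels $m\le l$ sum to at most $2f(2^l)$.
Using~\eqref{eq:stretch} for the linear term of $\tilde f$, we get
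\[\cost_{\tilde f}(P)\le O(\lambda)\Bigl(\alpha\sum_iw_i\,d(s_i,t_i)
+\sum_{l\in\Lcal}f(2^l)C_l\Bigr)\le O(\lambda)\cost_{\tilde f}(P^*).\]
Nonzero loads are at least $1$, so Lemma~\ref{lem:prune} yields
$\cost_f(P)=O(\log k)\OPT_f$. Theorem~\ref{thm:known} follows.

\section{Crowded Points}
\label{sec:crowded}

The factor $\lambda$ in Corollary~\ref{cor:pack}(a) is needed already when
$F$ is a line segment. In this section we remove it for points around which
$F$ looks very different from a line. Let $K=2^{14}$, and recall that
$r_j=2^{j+3}$.

\begin{definition}
A $j$-near point $z$ is \emph{$j$-crowded} if $B(z,40r_j)$ contains an
$r_j$-separated set of more than $K$ points that are $j$-near.
\end{definition}

\begin{lemma}
\label{lem:crowded}
For each $j$, let $Z_j$ be an $r_j$-separated set of $j$-crowded points. Then
$\sum_j2^j|Z_j|\le44b$.
\end{lemma}

\paragraph{Intuition.}
Spread mass $b$ along $F$ and move up through the scales. We maintain that
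each piece of a path of $P^*$ has enough mass near it to pay for the distance
between its ends, apart from what it rents. A crowded ball holds much more
mass than any one path needs in order to cross it. So we can replace that
mass by a smaller atom at the center, and use the savings to pay for the
crowded points.

\paragraph{Analysis.}
An \emph{arc} is a subpath $\gamma\subseteq\Gamma$ of some $P_i^*$. Its ends
$u,v$ may lie inside edges. Let $\rho(\gamma)$ be the length of the part of
$\gamma$ outside $F$, and let $\gain(\gamma)=d(u,v)-\rho(\gamma)$. Write
$B(\gamma,\delta)$ for the set of points of $\Gamma$ within $\delta$ of
$\gamma$. A finite measure $\nu$ on $\Gamma$ is \emph{$\delta$-adequate} if
\[\nu(B(\gamma,\delta))\ge\gain(\gamma)\qquad\text{for every arc }\gamma.\]
The length measure on $F$ has total mass $b$ and is $\delta$-adequate for
every $\delta\ge0$.

\begin{claim}
\label{clm:step}
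If $\nu$ is $2^j$-adequate, then there is a $2^{j+11}$-adequate measure
$\nu'$ with $\nu'(\Gamma)\le\nu(\Gamma)-2^{j-2}|Z_j|$.
\end{claim}

\begin{proof}
Write $r=r_j$ and $\Delta=128r=2^{j+10}$. We first show that
\begin{equation}
\label{eq:mass}
\nu(B(z,3\cdot2^j))\ge2^{j-1}\qquad\text{for every $j$-near point }z.
\end{equation}
Let $x$ be a $j$-anchored terminal within $2^j$ of $z$. Follow its path in
$P^*$ until the distance from $x$ first equals $2^j$. This happens because
$\class(x)\ge j$. The resulting arc $\gamma$ has gain at least
$2^j-2^{j-3}$, and $B(\gamma,2^j)\subseteq B(z,3\cdot2^j)$. This
proves~\eqref{eq:mass}. For $r$-separated points, the balls
in~\eqref{eq:mass} are disjoint.

Let $Q$ be a maximal $82r$-separated subset of $Z_j$, and let
$U=\bigcup_{q\in Q}B(q,\Delta)$. Obtain $\nu'$ from $\nu$ by removing all
mass in $U$ and then placing an atom of mass $4\Delta$ at each $q\in Q$.

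We first bound the total mass. The balls $B(q,41r)$ for $q\in Q$ are disjoint
subsets of $U$. Since $q$ is crowded, \eqref{eq:mass} shows that each has
$\nu$-mass at least $K2^{j-1}=8\Delta$. So the atoms have total mass at most
$\nu(U)/2$. Each $z\in Z_j$ is within $82r$ of $Q$, so
$B(z,3\cdot2^j)\subseteq U$. Hence $\nu(U)\ge2^{j-1}|Z_j|$, and
\[\nu'(\Gamma)\le\nu(\Gamma)-\nu(U)/2\le\nu(\Gamma)-2^{j-2}|Z_j|.\]

Next we show that $\nu'$ is $2\Delta$-adequate. Fix an arc $\gamma$ from $u$
to $v$. Let $\psi(y)=d(u,y)$, which is a $1$-Lipschitz function, and let
$Q'=Q\cap B(\gamma,2\Delta)$. Remove from $[0,d(u,v)]$ the open intervals
$(\psi(q)-2\Delta,\psi(q)+2\Delta)$ for $q\in Q'$. Ignoring isolated points,
what remains is a finite family of closed intervals $I_1,I_2,\dots$. They are
pairwise at least $4\Delta$ apart, and
\[\sum_t|I_t|\ge d(u,v)-4\Delta|Q'|.\]
For each $t$, take the first point of $\gamma$ at which $\psi=\max I_t$, and
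the last earlier point at which $\psi=\min I_t$. The arc $\gamma_t$ between
them satisfies $\psi(\gamma_t)\subseteq I_t$ and
$\gain(\gamma_t)\ge|I_t|-\rho(\gamma_t)$.

Since $\psi$ is $1$-Lipschitz, the sets $B(\gamma_t,2^j)$ are pairwise
disjoint. In particular, $\sum_t\rho(\gamma_t)\le\rho(\gamma)$. Moreover,
every $q\in Q$ is at distance at least $2\Delta$ from $\gamma_t$. For
$q\in Q'$ this follows from the values of $\psi$, and for $q\notin Q'$ from
the definition of $Q'$. So the sets $B(\gamma_t,2^j)$ avoid $U$, and $\nu'$
agrees with $\nu$ on them. The set $B(\gamma,2\Delta)$ contains these sets
and the atoms at $Q'$. Therefore
\[\nu'(B(\gamma,2\Delta))\ge\sum_t\gain(\gamma_t)+4\Delta|Q'|
\ge d(u,v)-\rho(\gamma).\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crowded}]
Fix a residue class modulo $11$. Start with the length measure on $F$ and
apply Claim~\ref{clm:step} to the scales of this class in increasing order.
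The mass starts at $b$ and stays nonnegative, so the sum of $2^{j-2}|Z_j|$
over the class is at most $b$. Adding the $11$ classes proves the lemma.
\end{proof}

\section{Oblivious Buy-at-Bulk}
\label{sec:obl}

We now prove Theorem~\ref{thm:obl}. All nonnegative integers will be levels,
and we choose the images $\varphi(p)$ so that different levels share edges.

\paragraph{Intuition.}
Suppose that the nodes of level at least $m$ in some region can be covered by
few small balls. We want them to have only $O(1)$ images. Mapping all nodes
to one net does not ensure this, since nodes of lower levels may put many net
points into the region. We therefore \emph{retire} a node once many separated
nodes of its level or above surround it, and we insist on few images only for
nodes that are never retired. The difficulty is that an image must be chosen
before we know which nodes these are.

\subsection{Choosing Images}

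Consider the following abstract problem with a parameter $r>0$. In each step,
one item arrives at a point of a metric space. Then some items, possibly
including the new one, are retired forever. Items that have arrived and are
not retired are \emph{active}. At the end of the step, the new item must be
given an image.

\begin{lemma}
\label{lem:snap}
Suppose that after the retirements of each step, no ball of radius $10r$
contains an $r$-separated set of more than $K$ active items. There is a
deterministic online rule with the following properties.
\begin{enumerate}
\item[(a)] The image of an item is within $6r$ of it, and is the position of
  an item that has arrived.
\item[(b)] In any ball of radius $10r$, the items that are never retired have
  at most $2K^2(K+1)$ distinct images.
\end{enumerate}
\end{lemma}

\begin{proof}
The rule opens \emph{centers} at active items. The \emph{founders} of a
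center are the items within $r$ of it that are active when it is opened. A
center is \emph{live} as long as one of its founders is active. An active
item $x$ is \emph{settled} if it is a founder of some center, or if there is
a live center within $4r$ of $x$ that was opened in a step before $x$
arrived.

After the retirements of a step, as long as some active item is unsettled, we
open a center at such an item. The item becomes a founder, so this process
ends. If the new item is active, its image is the position of the
\emph{oldest} live center within $6r$ of it. There is one because the item is
settled. If the new item is retired, its image is its own position. Property
(a) is immediate.

We claim that at the end of each step, any ball $B(o,8r)$ contains at most
$K(K+1)$ live centers. Each of them has an active founder in $B(o,9r)$. A
maximal $r$-separated set of active items in $B(o,9r)$ has at most $K$
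members, and each of our centers is within $2r$ of one of them. So the
centers split into at most $K$ groups of diameter at most $4r$.

Take one group, and let its oldest center $y$ be opened in step $\tau$.
Suppose another center of the group was opened at the item $x$. At that
moment $y$ was live and within $4r$ of $x$, and yet $x$ was unsettled. So $x$
arrived in step $\tau$ or earlier, and it was active at the end of step
$\tau$. Now let $x,x'$ be two such items, where the center at $x$ was opened
first. Then $x'$ was active at that opening. If $d(x,x')\le r$, then $x'$
would have become a founder, and no center would have been opened at it.
Hence these items are $r$-separated, lie in $B(y,4r)$, and are all active at
the end of step $\tau$. There are at most $K$ of them, so the group has at
most $K+1$ centers. This proves the claim.

Next, let $X$ be a set of never-retired items of diameter at most $2r$. Let
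$x_1$ be its first member, arriving in step $\tau_1$. If $x_1$ ever becomes a
founder, let $\tau_2$ be the first step in which it does. Consider any
$x\in X$ at the end of its own step, and let $y$ be the center that gives its
image.
\begin{itemize}
\item Suppose $x_1$ is not yet a founder. As $x_1$ is settled, some live
  center within $4r$ of $x_1$ was opened before step $\tau_1$. That center is
  within $6r$ of $x$, so $y$ was also opened before step $\tau_1$. Since $y$
  is still live, it was live at the end of step $\tau_1$.
\item Suppose $x_1$ is a founder. A center that it founded in step $\tau_2$
  is still live and is within $3r$ of $x$. So $y$ was opened no later than
  step $\tau_2$, and it was live at the end of that step.
\end{itemize}
In both cases $y\in B(x_1,8r)$. Applying the claim to steps $\tau_1$ and
$\tau_2$ shows that $X$ has at most $2K(K+1)$ images.

Finally, a maximal $r$-separated set of never-retired items in a ball of
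radius $10r$ has at most $K$ members. So the never-retired items in that ball
are covered by $K$ sets of diameter at most $2r$. This proves (b).
\end{proof}

\subsection{Sharing Edges Between Levels}

\paragraph{Algorithm.}
We run Algorithms~\ref{alg:hub} and~\ref{alg:leg} with
$\Lcal=\{0,1,2,\dots\}$. For each scale $j$, we run one copy of the rule of
Lemma~\ref{lem:snap} with $r=r_j$. Its items are the nodes of scale $j$ from
all levels, in order of creation. Algorithm~\ref{alg:image} specifies the
retirements. A retired node keeps its image and is still used for routing.

\begin{algorithm}[ht]
\caption{Image of a new node $p$ of scale $j$}
\label{alg:image}
\begin{algorithmic}[1]
\FOR{each active node $q$ of scale $j$, including $p$}
\STATE Let $T$ be the set of nodes in $B(q,20r_j)$, retired or not, with
scale $j$ and level at least $\level(q)$
\STATE Retire $q$ if $T$ has an $r_j$-separated subset of $K+1$ nodes
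\ENDFOR
\STATE Choose $\varphi(p)$ by the rule of Lemma~\ref{lem:snap}
\end{algorithmic}
\end{algorithm}

\paragraph{Analysis.}
The hypothesis of Lemma~\ref{lem:snap} holds. Indeed, if a ball of radius
$10r_j$ contained $K+1$ active nodes that are $r_j$-separated, then one of
lowest level among them would have been retired. Part (a) of the lemma
gives~\eqref{eq:phi}, so the bounds of Section~\ref{sec:connect} apply.

Let $L$ be the number of levels that have a node. Densities are at most
$2\lambda D$, and $k\le2D$. Hence both $L$ and $\lambda$ are $O(\log(2D))$.

Fix $m\ge0$, and consider only nodes of level at least $m$. Call such a node
\emph{good} if it is near and is never retired, and \emph{bad} otherwise.

\begin{lemma}
\label{lem:bad}
The bad nodes have total size $O(\beta_m+Lb)$.
\end{lemma}

\begin{proof}
The far nodes have total size $O(\beta_m)$ by Lemma~\ref{lem:far}. Call a
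node of scale $j$ crowded if its position is $j$-crowded. By
Lemma~\ref{lem:crowded}, the crowded nodes of any one level have total size
at most $44b$. So all crowded nodes contribute at most $44Lb$.

Every other bad node $p$ is near, retired and not crowded. Let
$p\in N_{l,j}$. It was retired because of $K+1$ nodes in $B(p,20r_j)$ that
are $r_j$-separated and have scale $j$ and level at least $l$. Since $p$ is
not crowded, one of them is far. We charge $p$ to this far node $q$, which
has the same size as $p$.

The nodes of one level that are charged to $q$ are near, $r_j$-separated, and
within $40r_j$ of each other. They are not crowded, so there are at most $K$
of them. Only levels between $m$ and $\level(q)$ charge $q$. Thus $q$
receives a total charge of at most $K(\level(q)-m+1)\size(q)$. By
Lemma~\ref{lem:far}, the charges sum to $O(\beta_m)$.
\end{proof}

\begin{lemma}
\label{lem:union}
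$c(H_{\ge m})=O(\beta_m+Lb)$.
\end{lemma}

\begin{proof}
First consider links with a bad end. Suppose that $G_{l,j}$, with $l\ge m$,
has $s$ bad nodes. By Lemma~\ref{lem:girth}, at most $4s$ links join two of
them. The good neighbors of a bad node lie within $4r_j$ of it and are never
retired. Since $N_{l,j}$ is $r_j$-separated, at most $K$ of them have scale
$j$. Likewise, at most $K$ have scale $j+1$. So at most $(2K+4)s$ links of
$G_{l,j}$ have a bad end, and each has an image of length $O(2^j)$. A node
belongs to at most two graphs. By Lemma~\ref{lem:bad}, the images of all
links with a bad end have total length $O(\beta_m+Lb)$.

Now consider links with two good ends. Let $Y_j$ be a maximal $r_j$-separated
set of good nodes of scale $j$, taken from all levels $l\ge m$ together. A
link of $G_{l,j}$ with two good ends has an end of scale $j$, so both of its
ends lie in $B(y,5r_j)$ for some $y\in Y_j$. By Lemma~\ref{lem:snap}(b), the
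good nodes of scales $j$ and $j+1$ in this ball have $O(1)$ images in total,
over all levels. The links between them therefore have only $O(1)$ distinct
images, each of length $O(2^j)$. The total length of these edges is
$O(\sum_j2^j|Y_j|)$, which is $O(\lambda b)=O(\beta_m)$ by
Corollary~\ref{cor:pack}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obl}]
Let $P^*$ be any routing and let $m\ge0$. Take $F$ to be the set of edges
with load at least $2^m$ in $P^*$. Lemmas~\ref{lem:rent} and~\ref{lem:union},
together with~\eqref{eq:ref}, give
\[\cost_{2^m}(P)=O(2^m\beta_m+2^mLb)\le O(\lambda+L)\cost_{2^m}(P^*).\]
Rounding $M$ to a power of two changes $\min\{x,M\}$ by a factor of at most
$2$. So for every integer $M\ge1$,
\begin{equation}
\label{eq:allM}
\cost_M(P)\le O(\log(2D))\cost_M(P^*).
\end{equation}

Now let $f$ be any cost function. Set $a_M=2f(M)-f(M-1)-f(M+1)$ for
$1\le M<D$, and $a_D=f(D)-f(D-1)$. These coefficients are nonnegative, and
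\[f(x)=\sum_{M=1}^Da_M\min\{x,M\}\qquad\text{for }x\in\{0,1,\dots,D\}.\]
All loads lie in this range. Take $P^*$ to be optimal for $f$,
multiply~\eqref{eq:allM} by $a_M$, and sum over $M$. We obtain
$\cost_f(P)\le O(\log(2D))\OPT_f$. The routing $P$ does not depend on $f$, so
this holds for all cost functions simultaneously.
\end{proof}

\end{document}
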